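\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\ov}{\overline}

\title[Torsion and exponents of class groups]
{Torsion and Exponents of Class Groups of Imaginary Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\maketitle

\section*{Introduction}
Let $d$ be a positive squarefree integer and $k_d = \Q(\sqrt{-d}\,)$.
We write $\Cl(d)$, $h(d)$ and $E(d)$ for the class group of $k_d$, its
order and its exponent, and $\omega(d)$ for the number of prime factors
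of $d$. The kernel and the image of the $m$-th power map on $\Cl(d)$
are denoted by $\Cl(d)[m]$ and $\Cl(d)^m$; the product of their orders
is $h(d)$. An integral ideal $\fa \ne (1)$ of $k_d$ will be called
{\em split} if it is prime to its conjugate. If $\fa$ is split and
$\fa^m$ is principal, then no generator of $\fa^m$ is rational, and so
\begin{equation}\label{E0}
  d \le 4\, (N\fa)^m .
\end{equation}

This inequality is the basis of the standard lower bounds for $E(d)$.
In answer to a question of Iwasawa, Boyd \& Kisilevsky \cite{BK} and
Weinberger \cite{Wei} applied it to the least split prime; under the
generalized Riemann hypothesis this gives $E(d) \gg \log d/\log\log d$.
Pappalardi \cite{Pap} proved the same bound unconditionally for almost
all $d$. Under the same hypothesis, Ellenberg \& Venkatesh \cite{EV}
used (\ref{E0}) and its analogues in higher degree to prove
$\# \Cl(d)[m] \ll d^{1/2 - 1/2m + \eps}$, and Ellenberg, Pierce \& Wood
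\cite{EPW} removed the hypothesis for almost all fields. On average
over $d$, Heath-Brown \& Pierce \cite{HBP} increased the saving $1/2m$
to $3/(2m+2)$ for primes $m \ge 5$; see also Frei \& Widmer \cite{FW}
and Koymans \& Thorner \cite{KT}. The recently announced zero-free
half-plane \cite{OA} provides small split primes unconditionally (cf.
Frei, Sofos \& Widmer \cite{FSW}); we will not use it.

In all these results the exponent is bounded below by no more than a
multiple of $\log d$, and the saving for the $m$-torsion is $O(1/m)$.
No supply of small primes can change this, because (\ref{E0}) says
nothing once $(N\fa)^m$ exceeds $d$.

In this paper we will pass both barriers. We show that
$$ E(d) > (\log d)^{1 + \log 2 - \eps}
   \qquad (1 + \log 2 = 1.693\ldots) $$
for almost all $d$, and that for every $\gamma > 1/(1+\log 2) =
0.590\ldots$ the bound
$$ \# \Cl(d)[m] < h(d)\, d^{-m^{-\gamma}} $$
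holds, outside a set of density $O(m_0^{-c})$, for all $m$ between
$m_0$ and $(\log d)^{1/\gamma}$ at once. For almost all imaginary
$V_4$-extensions of $\Q$ we find an ideal class of order greater than
$(\log D)^{2-\eps}$, where $D$ is the discriminant. All of this is
unconditional.

The proof consists of two parts. The first is algebraic. It starts from
the phenomenon measured by the unit index in Kuroda's class number
formula (see Kuroda \cite{Kur}, Kubota \cite{Kub} and Lemmermeyer
\cite{Lem}): a product of numbers from quadratic subfields may become a
square in their compositum. We give a condition, which concerns each
subfield separately, under which a product over $2^r$ subfields becomes
a $2^{r-1}$-th power. This improves (\ref{E0}) by a factor $2^{r-1}$ in
the exponent. The second part is a counting argument, which shows that
any large set of fields contains $2^r$ fields satisfying the condition.

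Congruences modulo $2^r$ along $r$-dimensional cubes of quadratic twists
are due to Smith \cite{Smi}. They were applied to multiquadratic fields
by Koymans \& Pagano \cite{KP}, and they also occur in recent work on
elliptic curves (see Burungale \& Tian \cite{BT}). Bounding heights from
below by ramification goes back at least to Silverman \cite{Sil}, and
heights were applied to exponents of class groups of CM-fields by
Amoroso \& Dvornicich \cite{AD}. The cubes are found with a theorem of
Erd\H{o}s \cite{Erd}. Our contribution is to combine these ideas, so
that $2$-adic congruences restrict the orders of ideal classes, odd
orders included.

\section{Cubes of Quadratic Fields}
Let $r \ge 1$ and $n = 2^r$. Given a squarefree integer $d_0 \ge 1$ and
$2r$ distinct odd primes $p_{i,j} \nmid d_0$ ($1 \le i \le r$;
$j = 0, 1$), we call the $n$ numbers
$$ d_x = d_0\, p_{1,x_1} \cdots p_{r,x_r}, \qquad x \in \{0,1\}^r, $$
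a {\em cube} with base $d_0$. The fields $k_x = \Q(\sqrt{-d_x}\,)$ are
the imaginary quadratic subfields of their compositum $M$, which has
degree $2n$.

To see what can be gained from $M$, suppose that a prime $\ell$ splits
in every $k_x$. Let $\fL$ be a prime of $M$ above $\ell$, and assume
that the primes $\fl_x$ of $k_x$ below $\fL$ all have order dividing $m$.
The relation
$$ (\fL/\ov{\fL})^n = \prod_x \fl_x/\ov{\fl}_x $$
shows that $\fL/\ov{\fL}$ has order dividing $nm$ in $\Cl(M)$. On the
other hand, the ramification at $d_0$ forces this order to be at least
about $n \log d_0/\log \ell$. The two factors $n$ cancel, and we are
back at (\ref{E0}). To do better we have to extract a root of the
product of the generators within $M$. This will be arranged as follows.

Let $\ov{\Q} \subset \C$ be the field of algebraic numbers. For each
prime $p$ fix an extension $v_p$ of the $p$-adic valuation to
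$\ov{\Q}$, with $v_p(p) = 1$. We also fix the following automorphisms
of $\ov{\Q}$:
\begin{itemize}
\item $\tau_\infty$ is complex conjugation;
\item $\tau_2$ is any automorphism with $\tau_2 \sqrt{2} = -\sqrt{2}$;
\item for odd $p$, $\tau_p$ is an element of the inertia group of $v_p$
      with $\tau_p \sqrt{p} = -\sqrt{p}$.
\end{itemize}

A {\em marking} of $k_d$ consists of a split ideal $\fa$, an integer
$m \ge 1$, a generator $\beta$ of $\fa^m$, and an $n$-th root $\theta$
of $\alpha = \beta/\ov{\beta}$. Put $a = N\fa$. Every prime dividing $a$
splits in $k_d$, so $(a,d) = 1$, and we have
\begin{equation}\label{E1.1}
  |\theta| = 1, \qquad v_\ell(\alpha) = \pm m\, v_\ell(a)
  \quad \text{for all primes}\ \ell .
\end{equation}
If $\chi$ is the quadratic character of $k_d$, then
$\sigma\alpha = \alpha^{\chi(\sigma)}$ for all automorphisms $\sigma$ of
$\ov{\Q}$. Hence there are $n$-th roots of unity $\zeta(\sigma)$ with
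\begin{equation}\label{E1.2}
  \sigma\theta = \zeta(\sigma)\, \theta^{\chi(\sigma)} .
\end{equation}
The {\em type} of the marking with respect to a factorization
$d = d_0p_1 \cdots p_r$, where the $p_i$ are odd primes, is the list of
the following data:
\begin{itemize}
\item the integers $m$ and $a$, and $v_\ell(\alpha)$ for the primes
      $\ell \mid a$;
\item $\zeta(\tau_2)$, and $\zeta(\tau_q)$ for the odd primes
      $q \mid d_0$;
\item the $r$-tuple $(\zeta(\tau_{p_1}), \ldots, \zeta(\tau_{p_r}))$.
\end{itemize}

\begin{prop}\label{P1}
Assume that the fields $k_x$ of a cube with base $d_0$ have markings
which are all of the same type, and let $\theta_x$ be the chosen roots.
Then $\xi = \prod_x \theta_x^2$ lies in $M$, and
\begin{equation}\label{E1.3}
  (d_0/8)^n \le a^{2m}.
\end{equation}
\end{prop}

The number of types is small. If many fields had a small split ideal of
small order, then a cube of them would share one type, contradicting
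(\ref{E1.3}). To make this precise, we use the following notation
throughout:
$$ X \ge 16, \qquad L = \log\log X, \qquad
   \log 3 \le T \le L - 4 \log L, \qquad Z = X^{e^{-T}}. $$
Thus $\exp(L^4) \le Z \le X^{1/3}$. A squarefree $d \le X$ is called
{\em $r$-admissible} if $d > X^{3/4}$, if $\omega(d) \le L^2$, and if
$d$ has distinct prime factors $p_1, \ldots, p_r$ with
$$ p_i \in I_i = \big[ Z^{2^{i+2}},\ X^{1/4r} \big]. $$

\begin{prop}\label{P2}
Let $X$ be sufficiently large and $1 \le r \le 2L$. There are at most
$2X/Z$ $r$-admissible $d \le X$ such that $k_d$ has a split ideal of
norm at most $Z$ whose class has order less than $2^{r-3} e^T$.
\end{prop}

It remains to find out how large we may take $r$. For the application
to $V_4$-extensions we have to count $d$ with weights. Let
$w \in \{1,2\}$, and for a set $\cE$ of squarefree integers put
$W(\cE) = \sum_{d \in \cE} w^{\omega(d)}$. The set of all squarefree
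$d \le X$ has weight $\asymp X (\log X)^{w-1}$. Fix a real number $\rho$
with
$$ 0 < \rho < \min(w, 1/\log 2), \qquad \text{and put} \quad
   \kappa = 1 + \rho \log 2. $$
We will see that most $d$ are $\lfloor \rho T \rfloor$-admissible, and
this leads to

\begin{prop}\label{P3}
There are $c, T_0 > 0$, depending only on $w$ and $\rho$, such that for
$T_0 \le T \le L - 4\log L$ there is a set $\cE = \cE(X,T)$ with
\begin{equation}\label{E1.4}
  W(\cE) \ll X (\log X)^{w-1} e^{-cT}
\end{equation}
and with the following property. If $d \le X$ is squarefree and not in
$\cE$, and if $1 \le m \le e^{\kappa T}/16$, then
\begin{enumerate}
\item[(i)] no split ideal of $k_d$ of norm at most $Z$ has a principal
           $m$-th power;
\item[(ii)] $\# \Cl(d)^m > Z^{1/4}$.
\end{enumerate}
\end{prop}

Letting $T$ vary, we obtain

\begin{thm}\label{T1}
Let $\gamma > 1/(1 + \log 2)$. There is a $c > 0$ such that, uniformly
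in $m_0 \ge 1$, all but $O(X m_0^{-c})$ of the squarefree $d \le X$
satisfy
\begin{equation}\label{E1.5}
  \# \Cl(d)[m] < h(d)\, d^{-m^{-\gamma}} \quad
  \text{for all integers $m$ with}\ m_0 \le m \le (\log d)^{1/\gamma}.
\end{equation}
\end{thm}

In particular, since $h(d) \ll d^{1/2} \log d$, we have
$\# \Cl(d)[m] \ll d^{1/2 - m^{-3/5}} \log d$ for any given $m$ and all
$d$ outside a set of upper density $O(m^{-c})$. Taking $T$ as large as
possible instead, we obtain

\begin{thm}\label{T2}
Let $\eps > 0$. There is a $c > 0$ such that all but $O(X (\log X)^{-c})$
of the squarefree $d \le X$ satisfy
\begin{equation}\label{E1.6}
  E(d) > (\log d)^{1 + \log 2 - \eps}.
\end{equation}
For these $d$, the same lower bound holds for the order of the class of
every split ideal of norm at most $\exp((\log\log X)^4)$.
\end{thm}

\section{The proofs}

\subsection*{Proof of (\ref{E1.3})}
We attach the index $x$ to all objects belonging to the marking of
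$k_x$. Let $S$ be the set of odd primes dividing $a \prod_x d_x$, and
let $\Omega$ be the field generated over $M$ by the $n$-th roots of
unity and the $\theta_x$. By (\ref{E1.2}), $\Omega$ is normal over $\Q$,
and its degree is a power of $2$. Since the $\alpha_x$ are units at all
primes not dividing $a$, the odd primes outside $S$ are unramified
in $\Omega$.

\begin{lemma}\label{L1}
The group $\Gal(\Omega/\Q)$ is generated by $\tau_\infty$, $\tau_2$ and
the $\tau_p$ with $p \in S$.
\end{lemma}

\begin{proof}
A proper subgroup of a finite $2$-group is contained in a subgroup of
index $2$. If the lemma were false, all these automorphisms would
therefore fix a quadratic subfield $\Q(\sqrt{b}\,)$ of $\Omega$, with $b$
squarefree. An odd prime $p \mid b$ would lie in $S$. But $\tau_p$ fixes
$\sqrt{b/p}$ and moves $\sqrt{p}$, so there is no such prime. Thus
$b \in \{-1, -2, 2\}$, and then $\sqrt{b}$ is moved by $\tau_\infty$ or
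by $\tau_2$.
\end{proof}

Let $\Lambda$ be the group of the $2n$ functions
$$ \lambda(x) = \pm (-1)^{e_1x_1 + \ldots + e_rx_r}
   \qquad (e_i \in \{0,1\}) $$
on $\{0,1\}^r$. For all $\lambda \in \Lambda$ and all $i$, $j$ we have
\begin{equation}\label{E2.1}
  \sum_x \lambda(x) = \begin{cases} \pm n & \text{if}\ \lambda = \pm 1, \\
       0 & \text{otherwise}, \end{cases} \qquad
  \sum_{x :\, x_i = j} \lambda(x) \in \{0, \pm n/2\}.
\end{equation}
Since $\sqrt{-d_x} = \sqrt{-d_0} \prod_i \sqrt{p_{i,x_i}}$, the function
$\chi_\sigma(x) = \chi_x(\sigma)$ belongs to $\Lambda$ for every
$\sigma$. The map $\sigma \mapsto \chi_\sigma$ induces an injection
$\Gal(M/\Q) \to \Lambda$, which is an isomorphism because both groups
have order $2n$. Now put
$$ \eta_\lambda = \prod_x \theta_x^{\lambda(x)}
   \qquad (\lambda \in \Lambda). $$

\begin{lemma}\label{L2}
For all $\sigma \in \Gal(\Omega/\Q)$ and $\lambda \in \Lambda$ we have
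\begin{equation}\label{E2.2}
  \sigma \eta_\lambda = \pm \eta_{\lambda \chi_\sigma}.
\end{equation}
If $q$ is an odd prime dividing $d_0$, then
$\tau_q \eta_\lambda = \eta_\lambda^{-1}$.
\end{lemma}

Let us first deduce Prop. \ref{P1} from this lemma. The numbers
$\xi_\lambda = \eta_\lambda^2$ satisfy
$\sigma \xi_\lambda = \xi_{\lambda\chi_\sigma}$. They therefore lie in
$M$ and are the conjugates of $\xi = \xi_1$. We will estimate the
rational number
$$ \Pi = N_{M/\Q}(1 - \xi) = \prod_{\lambda \in \Lambda}
   (1 - \xi_\lambda) $$
at every place.

Since $|\xi_\lambda| = 1$, we have $|\Pi| \le 4^n$.

Let $\ell$ be any prime. As the markings have the same type,
$s = v_\ell(\alpha_x)$ does not depend on $x$, and
$|s| = m\, v_\ell(a)$ by (\ref{E1.1}). Thus
$v_\ell(\xi_\lambda) = \frac{2s}n \sum_x \lambda(x)$. By (\ref{E2.1})
this equals $2s$ for $\lambda = 1$, equals $-2s$ for $\lambda = -1$, and
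vanishes otherwise. Choosing $\ell \mid a$, which is possible since
$a > 1$, we see that $\xi \ne 1$; hence $\Pi \ne 0$. Moreover
$v_\ell(\Pi) \ge -2m\, v_\ell(a)$ for every $\ell$. So $a^{2m}\Pi$ is a
nonzero integer.

Finally let $q$ be an odd prime dividing $d_0$. Then $q \nmid a$, and
each $\eta_\lambda$ is a unit for $v_q$. The inertia element $\tau_q$
acts trivially on the residue field, so Lemma \ref{L2} shows that
$v_q(\eta_\lambda - \eta_\lambda^{-1}) > 0$, that is,
$v_q(1 - \xi_\lambda) > 0$. But $1 - \xi_\lambda$ lies in $M$, where $q$
has ramification index $2$. Therefore $v_q(1 - \xi_\lambda) \ge \frac12$
for each of the $2n$ functions $\lambda$, and $v_q(\Pi) \ge n$.

The integer $a^{2m}\Pi$ is thus divisible by the $n$-th power of the odd
part of $d_0$. This gives $(d_0/2)^n \le 4^n a^{2m}$, which is
(\ref{E1.3}).

\begin{proof}[Proof of Lemma \ref{L2}]
The automorphisms that satisfy (\ref{E2.2}) for all $\lambda$ form a
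subgroup, so it suffices to consider the generators $\tau$ given by
Lemma \ref{L1}. By (\ref{E1.2}),
$$ \tau \eta_\lambda = z\, \eta_{\lambda\chi_\tau}, \qquad
   z = \prod_x \zeta_x(\tau)^{\lambda(x)}. $$
If $\zeta_x(\tau)$ does not depend on $x$, then $z = 1$ by
(\ref{E2.1}). There are four cases.

\medskip\noindent
(A) $\tau = \tau_\infty$. Since $|\theta_x| = 1$ we have
$\tau\theta_x = \theta_x^{-1}$, hence $\zeta_x(\tau) = 1$ for all $x$.

\medskip\noindent
(B) $\tau = \tau_2$, or $\tau = \tau_q$ with $q \mid d_0$ odd. Here
$\zeta_x(\tau)$ is part of the type, so $z = 1$. For $\tau = \tau_q$ we
also have $\chi_\tau = -1$, and this proves the last claim of the lemma.

\medskip\noindent
(C) $\tau = \tau_\ell$ with $\ell \mid a$ odd. Now $\chi_\tau = 1$, and
for any $x$, $y$ the number $u = \theta_x/\theta_y$ is a unit for
$v_\ell$ because the types agree. Therefore
$\zeta_x(\tau)/\zeta_y(\tau) = \tau u/u$ is an $n$-th root of unity
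congruent to $1$ at $v_\ell$. As $\ell$ is odd, it equals $1$. So
$z = 1$.

\medskip\noindent
(D) $\tau = \tau_p$ with $p = p_{i,j}$. If $x_i \ne j$, then
$p \nmid 2ad_x$. Hence $\chi_x(\tau) = 1$ and $\theta_x$ is a unit for
$v_p$, and as in (C) we find $\zeta_x(\tau) = \tau\theta_x/\theta_x = 1$.
If $x_i = j$, then $\zeta_x(\tau)$ is the $i$-th entry $\zeta_i$ of the
$r$-tuple in the common type. By (\ref{E2.1}), $z$ is $1$ or
$\zeta_i^{\pm n/2}$, so $z = \pm 1$.
\end{proof}

\subsection*{Proof of Prop. \ref{P2}}
We need Erd\H{o}s's theorem \cite{Erd} on complete $r$-partite
hypergraphs for parts of unequal size, and we include the proof.

\begin{lemma}\label{L3}
Let $0 < \delta \le 1$, and let $A_1, \ldots, A_r$ be finite sets with
$\# A_i \ge (2/\delta)^{2^{i-1}}$. Every subset $B$ of
$A_1 \times \cdots \times A_r$ of density at least $\delta$ contains a
product of $r$ sets with two elements each.
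\end{lemma}

\begin{proof}
For $u \in A_1$ let $B_u \subseteq A_2 \times \cdots \times A_r$ be the
fibre of $B$ over $u$; for $r = 1$ this product is a single point. Let
$\delta' \ge \delta$ be the density of $B$. By the Cauchy--Schwarz
inequality, the mean density of $B_u \cap B_{u'}$ over all pairs
$(u,u')$ is at least $\delta'^2$. The pairs with $u = u'$ contribute
$\delta'/\# A_1 \le \delta'^2/2$ to this mean. Hence there are
$u \ne u'$ such that $B_u \cap B_{u'}$ has density at least
$\delta_1 = \delta^2/2$. If $r = 1$ we are done. Otherwise we note that
$2/\delta_1 = (2/\delta)^2$ and use induction.
\end{proof}

For each $d$ counted in Prop. \ref{P2}, choose a factorization
$d = d_0p_1 \cdots p_r$ with $p_i \in I_i$, and a marking with
$a \le Z$ and $m < 2^{r-3}e^T$. Let $P_i$ be the power of $2$ with
$P_i \le p_i < 2P_i$. We have $p_1 \cdots p_r \le X^{1/4}$, and so
$$ X^{1/2} \le d_0 \le X/(P_1 \cdots P_r). $$
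We sort the numbers $d$ into classes according to $(P_1, \ldots, P_r)$,
$d_0$ and the type.

There are $\exp(O(L^2))$ possibilities for $(P_1, \ldots, P_r)$. For a
given $d_0$, the number of types is at most
$$ (\log X)^3 \cdot Z \cdot Z \cdot 2^{r(L^2+1)} = Z^2 \exp(O(L^3)). $$
Here the four factors account for $m$, for $a$, for the
$2^{\omega(a)} \le a$ choices of signs in (\ref{E1.1}), and for the at
most $\omega(d) + 1$ roots of unity. Since $Z \ge \exp(L^4)$, the number
of tuples $(P_i)$ times this bound is at most $Z^3$ for large $X$.

Fix a class, and let $B$ be the set of the tuples $(p_1, \ldots, p_r)$
occurring in it. Put $A_i = \Z \cap [P_i, 2P_i)$ and $\delta = 2Z^{-4}$.
Then
$$ \# A_i = P_i > \tfrac12 Z^{2^{i+2}} \ge Z^{2^{i+1}}
   = (2/\delta)^{2^{i-1}}. $$
Assume that $\# B \ge \delta P_1 \cdots P_r$. By Lemma \ref{L3}, $B$
contains a set $\prod_i \{p_{i,0}, p_{i,1}\}$ with
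$p_{i,0} \ne p_{i,1}$. All the corresponding numbers $d_x$ are
squarefree, so the $2r$ primes are distinct and do not divide $d_0$.
We have found a cube whose markings are of the same type, and
(\ref{E1.3}) yields
$$ 2m \log Z \ge 2^r \log (d_0/8) \ge 2^{r-2} \log X $$
for large $X$. This says $m \ge 2^{r-3} e^T$, a contradiction.

Hence every class has fewer than $\delta P_1 \cdots P_r$ members.
Summing over the types, over $d_0$ and over the $P_i$, we get at most
$Z^3 \delta X = 2X/Z$ numbers $d$, as claimed.

\subsection*{Proof of Prop. \ref{P3}}
Put $r = \lfloor \rho T \rfloor$. We take $T_0$ large; then $X$ and $Z$
are large, and $1 \le r \le 2L$. We will also take $c \le 1$. Then any
set of weight $O(X/\log X)$ satisfies (\ref{E1.4}); we call such sets
negligible. The set $\cE$ will be the union of three sets.

\subsubsection*{The inadmissible $d$}
Let $f$ be a multiplicative function supported on the squarefree
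integers, with $0 \le f(p) \le 4$ for all primes $p$. Then
\begin{equation}\label{E2.3}
  \sum_{d \le X} f(d) \ll \frac{X}{\log X}
  \exp\Big( \sum_{p \le X} \frac{f(p)}p \Big)
\end{equation}
with an absolute implied constant (Hall \& Tenenbaum
\cite[Theorem 01]{HT}). The $d \le X^{3/4}$ form a negligible set. So do
the $d$ with $\omega(d) > L^2$, since by (\ref{E2.3}) their weight is at
most
$2^{-L^2} \sum_{d \le X} \mu^2(d) 4^{\omega(d)}
 \ll 2^{-L^2} X (\log X)^3$.

If $d$ has at least $r - i + 1$ prime factors in $I_i$ for each $i$,
then we can choose distinct primes $p_r, p_{r-1}, \ldots, p_1$ in this
order. It is therefore enough to bound the weight of the set $\cE_i$ of
squarefree $d \le X$ with at most $r - i$ prime factors in $I_i$. Put
$T_i = T - i \log 2$. From $\rho \log 2 < 1$ and $i \le r \le \rho T$ we
get
$$ r - i \le \rho T_i, \qquad T_i \ge (1 - \rho \log 2)\, T. $$
By Mertens' theorem,
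$$ \sum_{p \in I_i} \frac1p \ge T_i - \log r - O(1), $$
and this is also true when $I_i$ is empty. Let $z = \rho/w < 1$. We apply
(\ref{E2.3}) with $f(p) = wz$ for $p \in I_i$ and $f(p) = w$ otherwise,
and we find
$$ W(\cE_i) \le z^{-(r-i)} \sum_{d \le X} f(d)
   \ll X (\log X)^{w-1}\, r^2 e^{-Q T_i}, $$
where $Q = w - \rho - \rho \log(w/\rho) > 0$. Summing over $i$, we see
that the inadmissible $d$ satisfy (\ref{E1.4}) for any
$c < \min(1, Q(1 - \rho\log 2))$.

\subsubsection*{The admissible $d$ for which {\rm (i)} fails}
We have $2^{r-3} e^T > e^{\kappa T}/16$. By Prop. \ref{P2} there are at
most $2X/Z$ such $d$. Each has weight at most $2^{L^2}$, and
$Z \ge \exp(L^4)$, so they form a negligible set.

\subsubsection*{The admissible $d$ with few small split primes}
Let $N$ be the number of odd primes $\ell \le Z^{1/2}$, so that
$Z^{1/3} \le N \le Z^{1/2}$, and let $\Sigma(d)$ be the sum of the
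Legendre symbols $(-d/\ell)$ over these primes. For $\ell \ne \ell'$ the
sum of $(-d/\ell\ell')$ over all integers $1 \le d \le X$ has absolute
value at most $\ell\ell' \le Z$. Hence
$$ \sum_{d \le X} \Sigma(d)^2 \le NX + N^2 Z \le 2NX. $$
There are thus at most $8X/N$ integers $d \le X$ with
$|\Sigma(d)| > N/2$, and the admissible ones among them form a
negligible set.

\medskip
Now let $d$ lie outside these three sets, and let
$m \le e^{\kappa T}/16$. Then (i) holds. The number of odd primes
$\ell \le Z^{1/2}$ that split in $k_d$ is at least
$$ \tfrac12 \big( N - \omega(d) + \Sigma(d) \big)
   \ge \tfrac14 N - \tfrac12 L^2 > Z^{1/4}. $$
Choose a prime ideal $\fl$ above each of them. If $\fl^m$ and $\fl'^m$
were in the same class for some $\ell \ne \ell'$, then
$\fa = \fl\, \ov{\fl'}$ would be a split ideal of norm at most $Z$ with
$\fa^m$ principal, contrary to (i). The classes of the $\fl^m$ are
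therefore distinct, and (ii) follows.

\subsection*{Proof of (\ref{E1.5})}
Take $w = 1$, and choose $\rho < 1$ so close to $1$ that
$\kappa\gamma > 1$. We may assume that $m_0$ is large. We may also
assume that $m_0 \le (\log X)^{1/\gamma}$, since otherwise there is
nothing to prove; so $X$ is large as well.

For $m_0 \le m \le (\log X)^{1/\gamma}$, let $T$ be the least integer
with $m \le e^{\kappa T}/16$. Then $e^T \asymp m^{1/\kappa}$, and
$$ T_0 \le \frac{\log m_0}{\kappa} \le T
   \le \frac{L}{\kappa\gamma} + O(1) \le L - 4\log L. $$
Since $1/\kappa < \gamma$ and $m$ is large, we have
$e^{-T}/4 \ge m^{-\gamma}$. For $d \notin \cE(X,T)$, part (ii) of
Prop. \ref{P3} now gives
$$ \frac{h(d)}{\# \Cl(d)[m]} = \# \Cl(d)^m > X^{e^{-T}/4}
   \ge d^{m^{-\gamma}}. $$
By (\ref{E1.4}), the union of the sets $\cE(X,T)$ over the integers $T$
between $\kappa^{-1} \log m_0$ and $L - 4\log L$ has
$O(X m_0^{-c/\kappa})$ elements. This proves Theorem \ref{T1}.

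\subsection*{Proof of (\ref{E1.6})}
Put $\kappa_1 = 1 + \log 2$ and $\kappa_2 = 2$. For $w \in \{1,2\}$ we
can choose $\rho$ such that $\kappa > \kappa_w - \eps$. Take
$T = L - 4\log L$. Then $Z = \exp(L^4)$, and
$$ e^{\kappa T}/16 = (\log X)^\kappa L^{-4\kappa}/16
   > (\log X)^{\kappa_w - \eps} $$
for large $X$. Since $\Cl(d)^{E(d)}$ is trivial, part (ii) of
Prop. \ref{P3} shows that $E(d) > (\log X)^{\kappa_w - \eps}$ for all
$d \notin \cE$. Hence there is a $c = c(\eps)$ with $0 < c < 1$ such that
\begin{equation}\label{E2.4}
  W\big( \{ d \le X : E(d) \le (\log X)^{\kappa_w - \eps} \} \big)
  \ll X (\log X)^{w - 1 - c}.
\end{equation}
The case $w = 1$ gives (\ref{E1.6}). The last claim of Theorem \ref{T2}
is part (i) of Prop. \ref{P3}.

\section{Biquadratic Fields}
Let $K$ be an imaginary $V_4$-extension of $\Q$ with discriminant $D$,
and let $E(K)$ be the exponent of its class group. When such fields are
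ordered by discriminant, their quadratic subfields typically have twice
as many ramified primes as a random quadratic field. We can then use
larger cubes.

\begin{thm}\label{T3}
Let $\eps > 0$. There is a $c > 0$ such that
$$ E(K) > (\log D)^{2 - \eps} $$
for all but a proportion $O((\log y)^{-c})$ of the imaginary
$V_4$-extensions $K/\Q$ with $D \le y^2$.
\end{thm}

\begin{proof}
We may assume that $\eps < 1$ and that $y$ is large. The fields $K$
correspond to the unordered pairs $d \ne d'$ of positive squarefree
integers via $K = k_dk_{d'}$. If $s$ is the least common multiple of $d$
and $d'$, then the conductor-discriminant formula gives
$s^2 \le D \le 64 s^2$. Each squarefree $s$ arises from
$(3^{\omega(s)} - 1)/2$ pairs, so the number of fields with $D \le y^2$
is $\gg y (\log y)^2$. A given $k_d$ is contained in at most
$2^{\omega(d)} y/d$ of them, because $d'$ is determined by
$(d,d')$ and $s/d$, where $(d,d')$ is the greatest common divisor.

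Extending an ideal class from $k_d$ to $K$ and taking the norm back
squares it. Therefore $E(d) \le 2E(K)$. If $K$ violates the claimed
bound, then
\begin{equation}\label{E3.1}
  E(d) \le 8 (\log y)^{2 - \eps}.
\end{equation}
It is thus enough to bound $y \sum 2^{\omega(d)}/d$, summed over the
squarefree $d \le y$ satisfying (\ref{E3.1}).

Put $y_0 = \exp((\log y)^{1 - \eps/4})$. The $d \le y_0$ contribute
$O(y (\log y_0)^2) = O(y (\log y)^{2 - \eps/2})$. We cover the remaining
$d$ by $O(\log y)$ intervals $(X/2, X]$ with $y_0 \le X \le 2y$. For
such $X$,
$$ (\log X)^{2 - \eps/4} \ge (\log y)^{2 - 3\eps/4}
   \ge 8 (\log y)^{2 - \eps}. $$
By (\ref{E2.4}), applied with $w = 2$ and $\eps/4$, each interval
contributes $O(y (\log y)^{1-c})$. The total is
$O(y (\log y)^{2 - \min(c,\eps/2)})$, and the theorem follows.
\end{proof}

The case $w = 2$ also says something about quadratic fields. The
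squarefree $d \le X$ with $E(d) > (\log X)^{2-\eps}$ have weight
$\gg X \log X$ by (\ref{E2.4}), while
$\sum_{d \le X} \mu^2(d) 4^{\omega(d)} \ll X (\log X)^3$. By the
Cauchy--Schwarz inequality there are $\gg X/\log X$ of them.

Here is a small example of Prop. \ref{P1}, in which $M$ is a
$V_4$-extension. Take $r = 1$, $d_0 = 7$, $p_{1,0} = 73$ and
$p_{1,1} = 41$. The numbers
$$ \beta_0 = \tfrac12 (1 + \sqrt{-511}\,), \qquad
   \beta_1 = \tfrac12 (15 + \sqrt{-287}\,) $$
have norm $2^7$ and generate seventh powers of primes above $2$, so
$a = 2$ and $m = 7$. We choose the signs of the square roots such that
$v_2(\beta_0) = v_2(\beta_1)$, and we put
$\theta_x = \beta_x/\sqrt{128}$. In both fields $\zeta(\tau_2) = -1$ and
$\zeta(\tau_p) = 1$ for odd $p$, so the types agree. The traces of
$\alpha_0$ and $\alpha_1$ are $-255/128$ and $-31/128$, and $\Pi$ is the
square of their difference. Thus $\Pi = 49/16$, and the estimate
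$v_7(\Pi) \ge n = 2$ is an equality. For $r \le 2$ the relation
$\xi \in M$ already follows from $\alpha_x = \beta_x^2/a^m$; for larger
$r$ it depends on the types.

Finally we note what the method does not give. It uses the prime factors
of $d$, so it says nothing when $d$ is prime; and for a fixed $m$ it does
not show that the exceptional set in Theorem \ref{T1} has density zero.
Lemma \ref{L3} provides cubes only while $2^r$ is smaller than $\log X$,
so the exponent $2$ in Theorem \ref{T3} is the limit of our counting
argument. The heuristics of Cohen \& Lenstra \cite{CL} suggest that
$E(d) > d^{1/2 - \eps}$ for almost all $d$, and this remains far out of
reach.

\begin{thebibliography}{99}

\bibitem{AD} F. Amoroso, R. Dvornicich,
{\em Lower bounds for the height and size of the ideal class group in
CM-fields}, Monatsh. Math. {\bf 138} (2003), 85--94

\bibitem{BK} D. W. Boyd, H. Kisilevsky,
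{\em On the exponent of the ideal class groups of complex quadratic
fields}, Proc. Amer. Math. Soc. {\bf 31} (1972), 433--436

\bibitem{BT} A. Burungale, Y. Tian,
{\em A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem
for elliptic curves with abelian two-division field}, arXiv:2611.11566

\bibitem{CL} H. Cohen, H. W. Lenstra,
{\em Heuristics on class groups of number fields}, Lecture Notes in
Math. {\bf 1068}, Springer 1984, 33--62

\bibitem{EPW} J. Ellenberg, L. B. Pierce, M. M. Wood,
{\em On $\ell$-torsion in class groups of number fields},
Algebra Number Theory {\bf 11} (2017), 1739--1778

\bibitem{EV} J. Ellenberg, A. Venkatesh,
{\em Reflection principles and bounds for class group torsion},
Int. Math. Res. Not. 2007, Art. ID rnm002

\bibitem{Erd} P. Erd\H{o}s,
{\em On extremal problems of graphs and generalized graphs},
Israel J. Math. {\bf 2} (1964), 183--190

\bibitem{FSW} C. Frei, E. Sofos, M. Widmer,
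{\em Some applications of the quasi-Riemann hypothesis to class groups
and small generators of number fields}, arXiv:2610.18491

\bibitem{FW} C. Frei, M. Widmer,
{\em Averages and higher moments for the $\ell$-torsion in class
groups}, Math. Ann. {\bf 379} (2021), 1205--1229

\bibitem{HT} R. R. Hall, G. Tenenbaum,
{\em Divisors}, Cambridge Tracts in Math. {\bf 90}, Cambridge 1988

\bibitem{HBP} D. R. Heath-Brown, L. B. Pierce,
{\em Averages and moments associated to class numbers of imaginary
quadratic fields}, Compos. Math. {\bf 153} (2017), 2287--2309

\bibitem{KP} P. Koymans, C. Pagano,
{\em A sharp upper bound for the $2$-torsion of class groups of
multiquadratic fields}, arXiv:2009.08399

\bibitem{KT} P. Koymans, J. Thorner,
{\em Bounds for moments of $\ell$-torsion in class groups},
arXiv:2309.07204

\bibitem{Kub} T. Kubota,
{\em \"Uber den bizyklischen biquadratischen Zahlk\"orper},
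Nagoya Math. J. {\bf 10} (1956), 65--85

\bibitem{Kur} S. Kuroda,
{\em \"Uber den Dirichletschen K\"orper},
J. Fac. Sci. Imp. Univ. Tokyo Sect. I {\bf 4} (1943), 383--406

\bibitem{Lem} F. Lemmermeyer,
{\em Kuroda's class number formula},
Acta Arith. {\bf 66} (1994), 245--260; arXiv:2607.27034

\bibitem{OA} OpenAI,
{\em The Quasi-Riemann Hypothesis: a zero-free half-plane
$\Re s > 7/8$}, preprint, 2026

\bibitem{Pap} F. Pappalardi,
{\em On the exponent of the ideal class group of $\Q(\sqrt{-d}\,)$},
Proc. Amer. Math. Soc. {\bf 123} (1995), 663--671

\bibitem{Sil} J. H. Silverman,
{\em Lower bounds for height functions},
Duke Math. J. {\bf 51} (1984), 395--403

\bibitem{Smi} A. Smith,
{\em $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's
conjecture}, arXiv:1702.02325

\bibitem{Wei} P. J. Weinberger,
{\em Exponents of the class groups of complex quadratic fields},
Acta Arith. {\bf 22} (1973), 117--124

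\end{thebibliography}

\end{document}
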